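\documentclass[11pt]{amsart}

\usepackage{amsmath, amssymb}
\newcommand{\Mg}{\overline{\mathcal{M}}_g}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\ve}{\varepsilon}
\newcommand{\red}{\mathrm{red}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ind}{Ind}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title{Splitting of singular fibers and slope inequalities without semistability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
An effective divisor of slope $s$ on the moduli space of stable curves gives the inequality $K_f^2\geq (12-s)\chi_f$ for semistable fibered surfaces whose general fiber lies outside the divisor. We prove that the inequality holds for all relatively minimal fibrations with such a general fiber, provided that $s\geq 6$, as is the case for all known divisors. In particular the Eisenbud--Harris bound holds in every even genus, whatever the singular fibers are. Bounds of this kind were obtained by Enokizono under the Morsification conjecture of Xiao and Reid. We replace that conjecture by a splitting theorem valid for all fiber germs.
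\end{abstract}
\maketitle

\section{Introduction}
Let $f:X\to B$ be a morphism from a smooth complex projective surface onto a smooth curve, whose general fiber is a connected curve of genus $g\geq 2$. We always suppose that $f$ is relatively minimal, so that no fiber contains a $(-1)$-curve. For a fiber $F$ put $e(F)=\chi_{\mathrm{top}}(F)+2g-2$. This integer is zero if $F$ is smooth and positive otherwise. The invariants
$$K_f^2=\omega_{X/B}^2,\qquad \chi_f=\deg f_*\omega_{X/B},\qquad e_f=\sum_F e(F)$$
satisfy Noether's formula $12\chi_f=K_f^2+e_f$, and Xiao's inequality $K_f^2\geq (4-4/g)\chi_f$ \cite{Xi}.

When the general fiber is not special in moduli and all fibers are semistable, much better bounds are available. Let $\lambda$ be the Hodge class and $\delta=\sum_i\delta_i$ the boundary class on the stack $\Mg$ of stable curves. Consider an effective divisor $D$ with no boundary components and with class $a\lambda-\sum_i b_i\delta_i$, where all $b_i>0$. Its slope is $s(D)=a/\min_i b_i$. If $f$ is semistable and its general fiber is not in $D$, then $D$ has nonnegative degree on $B$, and so
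\begin{equation}\label{slope}
K_f^2\geq (12-s(D))\chi_f.
\end{equation}
The main examples are the divisors of Harris--Mumford \cite{HM} in odd genus and of Eisenbud--Harris \cite{EH} in even genus.

It is an old problem to remove the semistability assumption from these bounds, and to write the difference of the two sides as a sum of nonnegative contributions of the fibers, called Horikawa indices. See \cite{Re} and the survey \cite{AK}. Semistable reduction does not solve it, since base change can decrease the ratio $e_f/\chi_f$. The case $g=4$ is due to Chen \cite{Ch} and Konno \cite{K1}. In odd genus Konno \cite{K2} derived the Harris--Mumford bound from Green's conjecture, the relevant case of which is now known by work of Voisin \cite{Vo}. For a Petri general fiber of any genus, geometric invariant theory gives the weaker coefficient $5-6/g$ \cite{FJ}.

A different strategy, described by Reid \cite{Re}, is to deform each singular fiber into simpler ones. The Morsification conjecture of Xiao and Reid predicts that one can always arrive at nodal curves and multiples of smooth curves. Many splittings were constructed by Arakawa--Ashikaga \cite{AA} and by Takamura \cite{T1,T2}, who verified a topological form of the conjecture for $g\leq 5$. Enokizono \cite{En} obtained slope equalities for general fibered surfaces whose fibers satisfy the conjecture. We will neither prove nor assume the conjecture. We show instead that a fiber can be split whenever it is numerically harmful to \eqref{slope}.

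To state this, let $k$ be an algebraically closed field of characteristic zero. A \emph{germ} is a regular scheme $S$, projective, flat and relatively minimal over $k[[t]]$, whose generic fiber is smooth and geometrically connected of genus $g$. We usually refer to a germ by its closed fiber $F$. Let $\lambda_S=\det H^0(S,\omega_{S/k[[t]]})$. If $S'$ is a semistable model of the generic fiber over $k[[t^{1/d}]]$, then
\begin{equation}\label{chidef}
\lambda_{S'}=t^{\chi_F}\,\lambda_S\otimes k[[t^{1/d}]]
\end{equation}
for a rational number $\chi_F\geq 0$ which does not depend on the choices. This is one of Tan's Chern numbers of $F$ \cite{Ta}.

A \emph{deformation} of $S$ is a flat projective scheme $\mathcal{S}$ over $k[[t,\ve]]$ which restricts to $S$ for $\ve=0$. Let $k'$ be an algebraic closure of $k((\ve))$. For each $c\in k'$ of positive valuation, the substitution $t=c+\tau$ gives a germ $F_c$ over $k'[[\tau]]$. Only finitely many $F_c$ are singular, and we say that $F$ \emph{splits} into these. We allow the case where there is only one.

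\begin{theorem}\label{split}
Every germ of genus $g\geq 2$ can be split, in finitely many steps, into germs $F$ each of which satisfies one of the following:
\begin{itemize}
\item[(a)] $F$ is a reduced nodal curve;
\item[(b)] $F_{\red}$ has simple normal crossings and $e(F)\leq 6\chi_F$.
\end{itemize}
\end{theorem}

The main point is a dimension count. Suppose that $F$ is reducible, with smooth components $C_i$ and normal bundles $N_i$. The surface has $\sum_i h^1(N_i)$ independent deformations which do not preserve all the $C_i$, while extending the function $t$ to the deformed surface imposes at most $g$ equations. So we can simplify $F$ if $\sum_i h^1(N_i)>g$. After a preliminary deformation, the opposite inequality turns out to imply (b). From Theorem \ref{split} we deduce our main result.

\begin{theorem}\label{main}
Let $D$ be an effective divisor on $\Mg$ as above, and let $s=\max\{s(D),6\}$. Let $f:X\to B$ be any relatively minimal fibration of genus $g$ whose general fiber is not in $D$. Then
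$$K_f^2=(12-s)\chi_f+\sum_F\Ind_D(F),$$
where $\Ind_D(F)$ is a nonnegative rational number which depends only on $D$ and the germ of $f$ along $F$, and vanishes for smooth fibers outside $D$. In particular $K_f^2\geq(12-s)\chi_f$.
\end{theorem}

\begin{corollary}\label{even}
Let $f:X\to B$ be a relatively minimal fibration of even genus $g\geq 4$, with general fiber $C$.
\begin{itemize}
\item[(i)] If all pencils of degree $g/2+1$ on $C$ satisfy the Petri condition, then
$$K_f^2\geq \frac{2(g-1)(3g+2)}{g(g+2)}\,\chi_f.$$
\item[(ii)] If $g+1=(r+1)(g-d+r)$ with both factors at least $2$, and $C$ has no $g^r_d$, then
$$K_f^2\geq \frac{6(g-1)}{g+1}\,\chi_f.$$
\item[(iii)] If $g=10$ and $C$ is not in the closure of the locus of curves on $K3$ surfaces, then $K_f^2\geq 5\chi_f$.
\end{itemize}
\end{corollary}

To our knowledge, for even $g\geq 6$ these bounds were previously available only under assumptions on the singular fibers.

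The proof also has a purely local consequence. Let $\delta_F$ be $1/d$ times the number of nodes in the closed fiber of the minimal regular semistable model over $k[[t^{1/d}]]$. The other Chern numbers of $F$ are $c_2(F)=e(F)-\delta_F$ and $c_1^2(F)=12\chi_F-c_2(F)$. Inequalities between them were studied by Lu--Tan \cite{LT}, and in connection with Morsification by Enokizono \cite{En}.

\begin{corollary}\label{chern}
Every germ of genus $g\geq 2$ satisfies $c_1^2(F)\geq\chi_F$.
\end{corollary}

Equality holds for an irreducible reduced fiber whose only singularity is an ordinary cusp.

We do not know whether \eqref{slope} holds for all relatively minimal fibrations if $s(D)<6$, and we know of no divisor with this property. The constant $6$ is the limit of our argument. Indeed, consider the genus $4$ fiber $2C+E_1+E_2$, where $C$ has genus $2$ and the $E_i$ are disjoint $(-2)$-curves meeting $C$ once. It has $\sum_i h^1(N_i)=g$, $e(F)=6$ and $\chi_F=1$.

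\section{Proofs of the main results}
We begin with three known facts about a germ $F$.

First, since the characteristic is zero, $h^0(\Oh_F)=1$ and $h^1(\Oh_F)=g$, even if $F$ is a multiple fiber (see \cite[III.11]{BHPV}). In particular $\lambda_S$ agrees with the determinant of cohomology of $\omega_{S/k[[t]]}$.

Second, for a flat projective family $\pi$ of Gorenstein curves, the line bundles $\lambda_j=\det R\pi_*\omega^{\otimes j}$ commute with base change. Mumford's isomorphism gives a trivialization $\Delta$ of $\lambda_1^{13}\otimes\lambda_2^{-1}$ over the locus of smooth fibers. For a germ, the conductor--discriminant formula \cite[Theorem 1]{Sa} says that
\begin{equation}\label{disc}
\ord_t\Delta=e(F).
\end{equation}

Third, suppose that $F=\sum_i n_iC_i$ and that $F_{\red}$ has simple normal crossings. Let $g_i$ be the genus of $C_i$ and $\mu$ the number of nodes of $F_{\red}$. Writing $m,n$ for the multiplicities of the two branches at a node, put
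$$\sigma=\sum_{\text{nodes}}\Big(\frac mn+\frac nm\Big),\qquad \beta=\sum_{\text{nodes}}\frac{\gcd(m,n)^2}{mn}.$$
From $F\cdot C_i=0$ and the definition of $e(F)$ we get
\begin{equation}\label{euler}
\sigma=-\sum_i C_i^2,\qquad e(F)=2g-2-\sum_i(2g_i-2)-\mu.
\end{equation}
Tan's formula \cite{Ta} (see also \cite{LT,EHN}) then reads
\begin{equation}\label{tan}
12\chi_F=3e(F)-\sigma-\beta.
\end{equation}
Here is how to check the normalization. Make a base change of sufficiently divisible degree $d$, normalize, and minimally resolve the resulting singularities of type $A$. This gives a reduced fiber with $d\beta$ nodes. The new relative dualizing sheaf is the pullback of $\omega(-Z)$, where $Z=F-F_{\red}$. The local Noether formula gives $12\chi_F=2\omega\cdot Z-Z^2+e(F)-\beta$. Adjunction and \eqref{euler} give $\omega\cdot Z=e(F)+\mu-\sigma$ and $Z^2=2\mu-\sigma$, and \eqref{tan} follows.

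\begin{proof}[Proof of Theorem \ref{split}]
For any germ $F=\sum_i n_iC_i$ put $M(F)=\sum_i n_i$. We will argue by induction on $e(F)+M(F)$.

\medskip
\emph{Step 1: the effect of a deformation.} Let $\mathcal{S}$ be a deformation of $S$. All its closed points lie on the regular Cartier divisor $S$, so $\mathcal{S}$ is regular. Replacing $\ve$ by a root of $\ve$ gives another deformation with the same $F_c$. Thus, in studying a given $F_c$, we may assume that $c\in\ve k[[\ve]]$ and that all components of $F_c$ are defined over $k((\ve))$.

The surface containing $F_c$ is then obtained from $\mathcal{S}$ by localizing and completing the base at $(t-c)$ and extending the residue field. Hence it is regular. Its generic fiber is smooth, because $k[[t,\ve]]\to k'[[\tau]]$ is injective. The dualizing sheaf is nef on $F$, hence on $F_c$. So $F_c$ is indeed a germ.

Let $h$ be a nonzero element of the fraction field of $k[[t,\ve]]$ with neither a zero nor a pole along $\ve=0$. Weierstrass preparation gives
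\begin{equation}\label{weier}
\ord_t h(t,0)=\sum_c\ord_\tau h(c+\tau,\ve).
\end{equation}
Applying this to $\Delta$ and using \eqref{disc}, we obtain
\begin{equation}\label{add}
e(F)=\sum_c e(F_c).
\end{equation}

Next write the divisor of $t-c$ on $\mathcal{S}$ as $\sum_j m_j\mathcal{D}_j$, with $\mathcal{D}_j$ prime. Then $M(F_c)=\sum_j m_j$. Each $\mathcal{D}_j$ is Cartier and flat over $k[[\ve]]$, and it restricts to a nonzero effective divisor $D_j$ on $S$. Since $F=\sum_j m_jD_j$, we have
\begin{equation}\label{mult}
M(F_c)\leq M(F).
\end{equation}
If equality holds, every $D_j$ is a prime divisor. In that case every component of $F$ is one of the $D_j$, and so it lifts to a divisor flat over $k[[\ve]]$.

\medskip
\emph{Step 2: deformations by gluing.} Let $\widehat S$ be the completion of $S$ along $F$. Choose a dense affine open set $U\subset\widehat S$ which contains the singular points of $F_{\red}$ and on which every $C_i$ is principal. Choose a second dense affine open set $V$ which avoids these singular points and satisfies $U\cup V=\widehat S$. After removing finitely many more points of $U$ from $V$, we may write
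$$\Oh(U\cap V)=\prod_i A_i[[x]]=:R,$$
where $A_i$ is the coordinate ring of the smooth affine curve $C_i\cap U\cap V$. In the $i$th factor, $t$ is a unit times $x^{n_i}$. Elements of $1+xA_i[[x]]$ have $n_i$th roots, so we can choose $x$ such that
\begin{equation}\label{normal}
t=u_ix^{n_i},\qquad u_i\in A_i^\times.
\end{equation}

Suppose we are given $t_U\in\Oh(U)[[\ve]]$ and $t_V\in\Oh(V)[[\ve]]$, both congruent to $t$ modulo $\ve$, and $x'\in R[[\ve]]$ congruent to $x$. Let $\gamma$ be the continuous automorphism of $R[[\ve]]$ which fixes $\ve$ and the $A_i$ and sends $x$ to $x'$. If
\begin{equation}\label{glue}
\gamma(t_V)=t_U,
\end{equation}
then gluing the trivial deformations of $U$ and $V$ by $\gamma$ gives a proper formal curve over $k[[t,\ve]]$. It is flat, because $\ve,t$ is a regular sequence on it. Since $F$ is a curve, an ample line bundle on $F$ lifts to all orders. By Grothendieck's existence theorem we obtain a deformation $\mathcal{S}$ of $S$.

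In the next two steps we use the following remark. If $\varphi,\psi\in k[[y_1,y_2]]$ generate an ideal primary to the maximal ideal, then the map $(\varphi,\psi)$ is finite and generically \'etale. So there is a nonzero power series $P$ such that $P(\varphi,\psi)$ vanishes on the locus $d\varphi\wedge d\psi=0$.

\medskip
\emph{Step 3: reduced fibers.} Suppose that $F$ is reduced. Choose $y_1,y_2\in\Oh(U)$ which are local coordinates at every singular point of $F$, and put
$$t_U=t+\ve(\alpha_1y_1+\alpha_2y_2),\qquad t_V=t,$$
with $\alpha_1,\alpha_2\in k$ general. By \eqref{normal}, equation \eqref{glue} is solved by $x'=t_U/u_i$.

The points of $\mathcal{S}$ where the fiber over $k[[t,\ve]]$ is neither smooth nor nodal form a closed set. Near a singular point of $F$ it is defined by $\partial t/\partial y_j=-\ve\alpha_j$ for $j=1,2$ and by the vanishing of the Hessian of $t$. By the remark above, applied to the two partial derivatives, a series $P(-\ve\alpha_1,-\ve\alpha_2)$ vanishes on this set. That series is nonzero for general $\alpha_j$. Every point of $\mathcal{S}$ specializes to a point of $F$, so the set is contained in $\ve=0$. Thus all the $F_c$ are of type (a).

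\medskip
\emph{Step 4: reduction to normal crossings.} Call a nonreduced germ \emph{transverse} if $F_{\red}$ has simple normal crossings and any two components which meet have different multiplicities. We claim that every nonreduced germ has a deformation for which $F_0$ is transverse. The construction follows the idea of Takamura's splitting criteria \cite{T1}.

Write $F=\sum_n nG_n$, where $G_n$ is the union of the components of multiplicity $n$, and only the nonempty $G_n$ are included. On $U$ we have $t=u\prod_n\varphi_n^n$, where $u$ is a unit and $\varphi_n$ is an equation of $G_n$. For general $\alpha_n\in k$ put
$$t_U=u\prod_n(\varphi_n+\ve\alpha_n)^n,\qquad t_V=t.$$
In a factor of $R$ with $n_i=n$, the functions $\varphi_n/x$ and $\varphi_m$ for $m\neq n$ are units. Hence \eqref{glue} is solved there by
$$x'=\frac{x}{\varphi_n}(\varphi_n+\ve\alpha_n)\prod_{m\neq n}\Big(1+\frac{\ve\alpha_m}{\varphi_m}\Big)^{m/n}.$$
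The divisor of $t$ on $\mathcal{S}$ is $\sum_n n\mathcal{G}_n$, where $\mathcal{G}_n$ is a lifting of $G_n$, given on $U$ by $\varphi_n=-\ve\alpha_n$.

We must check that over $k((\ve))$ the $\mathcal{G}_n$ are smooth, meet transversally, and have no triple intersections. As in Step 3, it suffices to work in the completed local ring at a singular point of $F_{\red}$, with those $\varphi_n$ which vanish there.
\begin{itemize}
\item Each $\varphi_n$ vanishes on its critical locus. So $\ve\alpha_n=0$ where $\mathcal{G}_n$ is not smooth over $k[[\ve]]$.
\item For $m\neq n$, the remark in Step 2 gives a nonzero series $P$ such that $P(-\ve\alpha_m,-\ve\alpha_n)=0$ where $\mathcal{G}_m$ and $\mathcal{G}_n$ are not transversal.
\item For distinct $l,m,n$, the function $\varphi_l$ is integral over $k[[\varphi_m,\varphi_n]]$. So there is a nonzero series $Q$ with $Q(-\ve\alpha_l,-\ve\alpha_m,-\ve\alpha_n)=0$ on $\mathcal{G}_l\cap\mathcal{G}_m\cap\mathcal{G}_n$.
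\end{itemize}
For general $\alpha_n$ each of these finitely many equations forces $\ve=0$, and the claim follows.

Since $F_0$ is nonreduced, $e(F_0)>0$. By \eqref{add} and \eqref{mult}, the number $e+M$ is no larger for $F_0$ than for $F$, and it is strictly smaller for every other $F_c$.

\medskip
\emph{Step 5: the dimension count.} Suppose that $F$ is transverse and reducible, and let $N_i=\Oh_{C_i}(C_i)$. Then $C_i^2<0$, so that $h^0(N_i)=0$ and $h^1(N_i)=g_i-1-C_i^2$. We claim that if
\begin{equation}\label{excess}
p:=\sum_i h^1(N_i)>g,
\end{equation}
then there is a deformation with $M(F_c)<M(F)$ for all $c$.

The vector field $\partial/\partial x$ identifies $A_i$ with the space of sections of $N_i$ over $U\cap V$. Choose $\theta_1,\dots,\theta_p\in\prod_iA_i\subset R$ whose \v{C}ech classes form a basis of $\bigoplus_iH^1(C_i,N_i)$. We also have
$$H^1(F,\Oh_F)=R/\big(tR+\Oh(U)+\Oh(V)\big),$$
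and $xR\cdot\partial t/\partial x=tR$ by \eqref{normal}. So there is a subspace $H\subset R$ of dimension $g$ with
\begin{equation}\label{span}
R=xR\cdot\frac{\partial t}{\partial x}+\Oh(U)+\Oh(V)+H.
\end{equation}

Introduce variables $w=(w_1,\dots,w_p)$. We look for power series in $w$ without constant term,
$$z\in xR[[w]],\quad v_U\in\Oh(U)[[w]],\quad v_V\in\Oh(V)[[w]],\quad o\in H[[w]],$$
such that the substitution $\gamma:x\mapsto x+\sum_j w_j\theta_j+z$ satisfies
\begin{equation}\label{kur}
\gamma(t+v_V)-(t+v_U)=o.
\end{equation}
The part of \eqref{kur} which is homogeneous of degree $q\geq 1$ in $w$ has the form
$$z^{(q)}\frac{\partial t}{\partial x}+v_V^{(q)}-v_U^{(q)}-o^{(q)}=r^{(q)},$$
where $r^{(q)}$ is determined by the $\theta_j$ and the terms of lower degree. By \eqref{span} we can solve these equations successively.

In a basis of $H$, the condition $o=0$ consists of $g$ equations lying in the maximal ideal of $k[[w_1,\dots,w_p]]$. Since $p>g$, their zero scheme has positive dimension by Krull's theorem. Normalizing a curve in it, we get a nonzero solution $w(\ve)\in(\ve k[[\ve]])^p$. After this substitution \eqref{kur} becomes \eqref{glue}, so we have a deformation $\mathcal{S}$.

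Suppose that $M(F_c)=M(F)$ for some $c$. By Step 1, after replacing $\ve$ by a root, every $C_i$ lifts to a divisor $\mathcal{C}_i\subset\mathcal{S}$ flat over $k[[\ve]]$. Write $w(\ve)\equiv\ve^l\bar w$ modulo $\ve^{l+1}$, with $0\neq\bar w\in k^p$. Then
$$\gamma(x)\equiv x+\ve^l\Big(\sum_j\bar w_j\theta_j+\bar z\Big)\pmod{\ve^{l+1}},\qquad \bar z\in xR.$$
In particular the deformation of the formal surface $\widehat S$ is trivial modulo $\ve^l$. As $h^0(N_i)=0$, the divisor $\mathcal{C}_i$ is the constant lifting of $C_i$ modulo $\ve^l$. Modulo $\ve^{l+1}$ it is therefore described by a section of $N_i$ over $U$ and a section of $N_i$ over $V$. Since $\bar z$ vanishes on $C_i$, compatibility with $\gamma$ says that the difference of these sections is, up to sign, the $i$th component of $\sum_j\bar w_j\theta_j$. Hence $\sum_j\bar w_j\theta_j$ is zero in $\bigoplus_iH^1(C_i,N_i)$. This contradicts the choice of the $\theta_j$ and proves the claim.

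\medskip
\emph{Step 6: the remaining fibers.} Let $F$ be transverse. If $F$ is irreducible, it is a multiple of a smooth curve, and \eqref{tan} gives $e(F)=4\chi_F$. So $F$ is of type (b).

Suppose now that $F$ is reducible and that \eqref{excess} fails. By \eqref{euler},
$$g\geq\sum_i(g_i-1)+\sigma=g-1-\frac{e(F)+\mu}{2}+\sigma,$$
that is, $e(F)\geq 2\sigma-\mu-2$. Together with \eqref{tan} this gives
\begin{align*}
12\chi_F-2e(F)&=e(F)-\sigma-\beta\ \geq\ \sigma-\beta-\mu-2\\
&=\mu-2+\sum_{\text{nodes}}\frac{(m-n)^2-\gcd(m,n)^2}{mn}.
\end{align*}
At each node $m\neq n$, so $|m-n|\geq\gcd(m,n)$ and the last sum is nonnegative. Moreover $\mu\geq 2$. To see this, take a component $C$ of maximal multiplicity $m$. The multiplicities of the other branches at the nodes on $C$ are all less than $m$, and they add up to $-mC^2\geq m$. We conclude that $e(F)\leq 6\chi_F$, so $F$ is again of type (b).

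\medskip
\emph{Step 7: conclusion.} Reduced germs were dealt with in Step 3. By Step 4, a nonreduced germ splits into a transverse germ with no larger value of $e+M$ and germs with smaller values. By Step 6, a transverse germ is either of type (b), or is reducible and satisfies \eqref{excess}. In the latter case Step 5 and \eqref{add} show that it splits into germs with smaller $e+M$. The theorem follows by induction, carried out over all ground fields $k$ at once.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We pass from splitting to slopes by conservation of a local index, as in \cite{Re,En}. After replacing $D$ by a multiple we may assume that $a$ and the $b_i$ are integers, and that $D+\sum_i(b_i-b)\delta_i$ is the divisor of a section
$$\Psi\in H^0(\Mg,a\lambda-b\delta),\qquad b=\min_i b_i.$$
More generally, let $\Psi$ be any section of this bundle with $a,b>0$, and put $s=\max\{a/b,6\}$. Let $F$ be a germ over a field $k\supset\mathbb{C}$, on whose generic fiber $\Psi$ does not vanish. Then $\Psi$ gives a nonzero rational section of $\lambda_S^{\otimes a}$, whose order we denote by $\nu(F)$. We claim that
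\begin{equation}\label{local}
e(F)\leq\frac sa\,\nu(F).
\end{equation}

Suppose first that $F$ is smooth or of type (a). By relative minimality $F$ is semistable. The classifying map $\Spec k[[t]]\to\Mg$ pulls $\lambda$ back to $\lambda_S$, and it meets $\delta$ with multiplicity equal to the number of nodes of $F$, which is $e(F)$. So $\nu(F)\geq b\,e(F)$, and \eqref{local} follows from $s\geq a/b$.

Suppose next that $F$ is of type (b). On a semistable model $S'$ over $k[[t^{1/d}]]$, the section $\Psi$ lies in $\lambda_{S'}^{\otimes a}$. By \eqref{chidef} this means that $\nu(F)\geq a\chi_F$. Hence
$$\frac sa\,\nu(F)\geq 6\chi_F\geq e(F).$$

Finally, let $\mathcal{S}$ be a deformation of an arbitrary $F$. Then $\Psi$ defines a rational section of $\lambda_1^{\otimes a}$ on $\Spec k[[t,\ve]]$, which is regular and nonzero at the generic point of $\ve=0$. Thus $\nu(F_c)$ is defined for every $c$, and \eqref{weier} gives $\nu(F)=\sum_c\nu(F_c)$, where the smooth $F_c$ are included in the sum. In view of \eqref{add}, inequality \eqref{local} holds for $F$ as soon as it holds for all the $F_c$. By Theorem \ref{split} it holds for every $F$.

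Now take the section $\Psi$ defined by $D$, and put $\Ind_D(F)=\frac sa\nu(F)-e(F)$. This is nonnegative by \eqref{local}, and it is zero for smooth fibers outside $D$. On $B$, the section $\Psi$ gives a nonzero rational section of $(\det f_*\omega_{X/B})^{\otimes a}$, so $a\chi_f=\sum_F\nu(F)$. By Noether's formula,
$$\sum_F\Ind_D(F)=s\chi_f-e_f=K_f^2-(12-s)\chi_f.\qedhere$$
\end{proof}

\begin{proof}[Proof of Corollary \ref{even}]
For (i) write $g=2d-2$. By \cite[Theorem 2]{EH} there is an effective divisor, whose smooth members have a pencil of degree $d$ violating the Petri condition, with class proportional to
$$(6d^2+d-6)\lambda-d(d-1)\delta_0-\sum_{i\geq1}b_i\delta_i,\qquad b_i\geq d(d-1).$$
Its slope is $6+\frac{14g+4}{g(g+2)}$. For (ii), by \cite[Theorem 1]{EH} there is an effective divisor, whose smooth members have a $g^r_d$, with class proportional to
$$(g+3)\lambda-\frac{g+1}{6}\delta_0-\sum_{i\geq1}i(g-i)\delta_i.$$
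Its slope is $6+\frac{12}{g+1}$. The locus in (iii) is a divisor of slope $7$ by \cite{FP}. In each case we apply Theorem \ref{main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{chern}]
Extending the ground field, we may assume that $k\supset\mathbb{C}$. The proof of \eqref{local} applies equally to sections $\Psi$ defined over $k$. By Cornalba--Harris \cite{CH}, the class $s\lambda-\delta$ is ample on the coarse moduli space for every rational $s>11$. So there are positive integers $a,b$ with $a/b=s$, and a section $\Psi$ of $a\lambda-b\delta$ which does not vanish at the stable limit of the generic fiber of $S$. For this section $\nu(F)=a\chi_F+b\delta_F$, and \eqref{local} becomes $e(F)\leq s\chi_F+\delta_F$. Letting $s$ decrease to $11$ gives $c_2(F)\leq 11\chi_F$, which is equivalent to $c_1^2(F)\geq\chi_F$.
\end{proof}

\end{document}
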